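\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\e{\epsilon}
\def\l{\lambda}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Om{\Omega}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cX{\mathcal{X}}
\def\dm{\mathsf{d}}
\def\bj{\mathbf{j}}
\def\bs{\mathbf{s}}
\def\by{\mathbf{y}}
\def\sC{\mathsf{C}}
\def\sJ{\mathsf{J}}
\def\sR{\mathsf{R}}
\def\sY{\mathsf{Y}}
\def\mom{\mathsf{p}}
\def\tp{\mathsf{t}}
\def\rin{\rho^{\rm in}}
\def\kin{k^{\rm in}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}
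\newcommand{\kb}[2]{|#1\rangle\langle\Om|_{#2}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}
\title{Cumulants and large deviations of a tagged particle in one-dimensional non-gradient exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the current and a tagged particle in one-dimensional nearest-neighbor exclusion processes with speed change. The rates are positive, local and reversible for the Bernoulli measures. Neither integrability nor the gradient condition is assumed. The initial law is Bernoulli, either stationary at any density in $(0,1)$ or with a small step. We prove that the generating function of the tagged particle position at time $T$ equals $\exp[\sqrt T\,\Gamma(s)+O(\log T)]$ on a complex disc independent of $T$, where $\Gamma$ is the function predicted by macroscopic fluctuation theory. The same holds for the current. Hence every cumulant, divided by $\sqrt T$, converges to its predicted value. We also obtain the large deviation function near its minimum. The proof conjugates the generator along a complex solution of the macroscopic equations, and uses a decay estimate for the non-gradient corrector.
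\end{abstract}

\section{Introduction and results}

\subsection{The exclusion process with speed change and a tagged particle}

The exclusion process with speed change is the Markov process $\eta(t)$ on $\{0,1\}^{\Z}$ with generator
\begin{equation}
\mathcal{L}f=\sum_{x\in\Z}c_x(\eta)\,[f(\eta^{x,x+1})-f(\eta)],
\label{gen}
\end{equation}
where $\eta^{x,x+1}$ is obtained by exchanging $\eta_x$ and $\eta_{x+1}$. The rate $c_x$ is the translate by $x$ of a function $c=c_0\ge c_->0$, which depends on finitely many coordinates and not on $\eta_0,\eta_1$. The last condition makes the Bernoulli measures $\nu_\rho$ reversible. We assume nothing else about $c$.

The choice $c=1$ is the symmetric simple exclusion process (SEP). A typical choice, such as $c=1+\eta_{-1}\eta_2$, has no known duality or Bethe ansatz. It is also {\it non-gradient}: the instantaneous current is not a discrete derivative. The diffusivity $D$ and the mobility $\sigma$ are then given by a variational formula over local functions $f$ \cite{Var,FUY}. With $\chi=\rho(1-\rho)$ and $\bar f$ the formal sum of the translates of $f$,
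\begin{equation}
\sigma(\rho)=2\chi D(\rho)=\inf_f\int c(\eta)\,\big[\eta_1-\eta_0+\bar f(\eta)-\bar f(\eta^{0,1})\big]^2d\nu_\rho .
\label{Dvar}
\end{equation}

We start from the product measure with density $\rin(y)=\rho_-$ for $y\le0$ and $\rin(y)=\rho_+$ for $y>0$. The tracer is the particle that is initially the leftmost one in $\{y\ge1\}$. Its position at time $T$ is $X_T$.

\subsection{Large deviations and cumulants of a tagged particle}

For the SEP, $X_T$ has Gaussian fluctuations of order $T^{1/4}$ \cite{Arr,JL} and large deviations at speed $\sqrt T$ \cite{SV}. Derrida and Gerschenfeld \cite{DG} computed the generating function of the current by Bethe ansatz. Imamura, Mallick and Sasamoto \cite{IMS} found a Fredholm determinant for the height at any site, and deduced the rate function of the tracer.

These formulas are expected to be one instance of a general law. Macroscopic fluctuation theory (MFT) \cite{MFT} predicts that in any diffusive single-file system every cumulant of the tracer is of order at most $\sqrt T$, with a coefficient determined by $D$ and $\sigma$ through a forward-backward parabolic system \cite{DG,KMS}. For the SEP this system was solved in \cite{MMS}. For general $D$ and $\sigma$, the predicted variance goes back to Kollmann \cite{Kol}, and the predicted fourth cumulant was evaluated by Grabsch and B\'enichou \cite{GB}.

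The rigorous theory of \eqref{gen} includes the hydrodynamic limit \cite{FUY}, with a rate \cite{FGW}, large deviations of the density on a torus \cite{BFG}, and refined results in equilibrium \cite{GY,GZ}. Gaussian fluctuations out of equilibrium have been obtained for gradient models \cite{JM,LS}, and the non-gradient case is listed as open in \cite{LS}. Results of these kinds do not determine the cumulants. A central limit theorem with moments shows only that the $n$-th cumulant is $o(T^{n/4})$ for $n\ge3$, and a large deviation limit cannot in general be differentiated.

In this article we prove the MFT prediction for all cumulants of the current and of the tracer, for every process \eqref{gen}, when $\rho_+$ and $\rho_-$ are equal or close. In place of an exact formula, we show that the generating functions have no zeros in a fixed complex disc.

\subsection{The height variable and the macroscopic equations}

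As in \cite{IMS}, we reach the tracer through the height
\begin{equation}
N(x,T)=\sum_{y\le x}\eta_y(T)-\sum_{y\le0}\eta_y(0),\qquad \{X_T\le x\}=\{N(x,T)\ge1\}.
\label{XN}
\end{equation}
The formal difference means that $N(0,T)$ is the net number of jumps from $1$ to $0$, and that $N(x,T)-N(x-1,T)=\eta_x(T)$.

Dots and primes denote derivatives in time and space, and a subscript $\rho$ denotes a derivative in the density. The MFT equations, for two fields on $\mathbb{R}\times(0,1)$, are
\begin{gather}
\dot k=Dk''+\tfrac12\sigma_\rho\,k'^2,\qquad -\dot h=Dh''+\tfrac12\sigma_\rho\,h'^2,\qquad \rho=\frac1{1+e^{-h-k}},\label{MFT}\\
k(y,0)=\kin(y):=\log\frac{\rin(y)}{1-\rin(y)}-\l1_{y\le0},\qquad h(y,1)=\l1_{y\le\xi}.\label{BC}
\end{gather}
Given the second equation, the first is equivalent to the usual $\dot\rho=(D\rho'-\sigma h')'$. The MFT prediction for $T^{-1/2}\log\E e^{\l N(\xi\sqrt T,T)}$ is the value of the action,
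\begin{equation}
\mu(\xi,\l)=\int\log\frac{1-\rin(y)}{1-\rho(y,0)}\,dy+\int_0^1\!\!\int\big(\rho\dot h-\chi Dh'k'\big)\,dy\,dt .
\label{mu}
\end{equation}
(The sign of $\mu$, and the sign and scale of $\xi$, differ from those of \cite{IMS}.) We fix $\rho_0\in(0,1)$ once and for all. Constants depend only on $c$ and $\rho_0$.

\begin{proposition}\label{prop:MFT}
The function $D$ is analytic near $\rho_0$. For small $\xi$, $\l$ and $\rho_\pm-\rho_0$, the problem \eqref{MFT}, \eqref{BC} has a solution, which is unique among those small in the norm of Appendix \ref{app}. The function $\mu$ extends holomorphically in $(\xi,\l,\rho_\pm)$, and $\mu(\xi,0)=0$. When $\rho_\pm=\rho_0$,
\begin{equation}
\mu=\rho_0\,\xi\l+\tfrac12v_0\l^2+O\big((|\xi|+|\l|)^3\big),\qquad v_0=2\chi(\rho_0)\sqrt{D(\rho_0)/\pi}.
\label{mu2}
\end{equation}
\end{proposition}

The analyticity of $D$ is shown in Section \ref{sec:cor}, and the rest in Appendix \ref{app}.

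\subsection{The generating function of the height}

\begin{theorem}\label{thm:N}
There are $\e>0$ and $C<\infty$ with the following property. If $|\rho_\pm-\rho_0|\le\e$ and $T\ge C$, there is a holomorphic function $R_T$ on $\{|\xi|,|\l|<\e\}\subset\mathbb{C}^2$, with $|R_T|\le C\log T$ and $R_T(\xi,0)=0$, such that
\begin{equation}
\E\,e^{\l N(x,T)}=\exp\Big[\sqrt T\,\mu\big(x/\sqrt T,\l\big)+R_T\big(x/\sqrt T,\l\big)\Big]
\label{main}
\end{equation}
for all integers $|x|<\e\sqrt T$ and all complex $|\l|<\e$.
\end{theorem}

The theorem follows from two propositions. Let $\cF$ be the Hilbert space with orthonormal basis $|A\rangle$, indexed by the finite sets $A\subset\Z$, and let $\Om=|\emptyset\rangle$. We write $(f,f_1)$ for the scalar product and $f\cdot f_1$ for the bilinear pairing. The shift $\tau|A\rangle=|A+1\rangle$ is written $\tau=e^{i\mom}$ with $|\mom|\le\pi$. Put $L=\sqrt{T+2}$. In both propositions $\e$ is small, $|\rho_\pm-\rho_0|\le\e$, $T\ge C$, and the constants do not depend on $\e$.

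\begin{proposition}\label{prop:fact}
There are holomorphic functions $S$ (scalar) and $\Theta,\check\Theta$ (with values in $\cF$) on $\{|\xi|,|\l|<\e\}$ such that
\[
|S|\le C\log T,\qquad \|\Theta-\Om\|+\|\check\Theta-\Om\|\le C\sqrt\e,
\]
and, for $x\in\Z$ and $\xi=x/L$,
\begin{equation}
\E\,e^{\l N(x,T)}=e^{L\mu+S}\;\Theta\cdot\tau^x\check\Theta .
\label{fact}
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:mom}
There is $\kappa>0$ such that $\|e^{\kappa L|\mom|}\check\Theta\|\le C$.
\end{proposition}

They are proved in Section \ref{sec:evol}, using Sections \ref{sec:cor} and \ref{sec:nf}.

\medskip\noindent
{\it Proof of Theorem \ref{thm:N}.} Take $\e\le\kappa/2$. By the Cauchy--Schwarz inequality,
\[
\|e^{iL\xi\mom}\check\Theta-\Om\|^2\le\|\check\Theta-\Om\|\,\|e^{\kappa L|\mom|}(\check\Theta-\Om)\|\le C\sqrt\e .
\]
For small $\e$, the holomorphic function $\Theta\cdot e^{iL\xi\mom}\check\Theta$ is therefore within $1/2$ of $1$, and it has a bounded logarithm. At $\xi=x/L$ it is the last factor in \eqref{fact}. Replacing $L$ by $\sqrt T$ changes the exponent by a bounded holomorphic function. Finally we subtract from the remainder its value at $\l=0$. This does not affect \eqref{main}, whose left side is $1$ at $\l=0$. \qed

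\subsection{The distribution of the tracer and its cumulants}

Let $\phi(\xi)$ be the critical value of $-\mu(\xi,\cdot)$ near $\l=0$, and let $\Gamma(s)$ be the critical value of $s\xi-\phi(\xi)$ near $\xi=0$. By \eqref{mu2}, both are well defined and holomorphic. For real arguments they are the local Legendre transforms
\[
\phi(\xi)=-\min_\l\mu(\xi,\l),\qquad \Gamma(s)=\max_\xi\,[s\xi-\phi(\xi)].
\]

\begin{theorem}\label{thm:X}
There is $\e>0$ such that the following holds uniformly for $|\rho_\pm-\rho_0|\le\e$ and large $T$. For integers $|x|<\e\sqrt T$ and complex $|s|<\e$,
\begin{align}
\P[X_T=x]&=\exp\big[-\sqrt T\,\phi(x/\sqrt T)+O(\log T)\big],\label{LD}\\
\E\,e^{sX_T}&=\exp\big[\sqrt T\,\Gamma(s)+O(\log T)\big].\label{GFX}
\end{align}
The remainder in \eqref{GFX} is holomorphic in $s$.
\end{theorem}

The proof is given in Section \ref{sec:X}. We denote cumulants by $\langle\,\cdot\,\rangle_c$.

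\begin{corollary}\label{cor}
Under the same conditions, for every $n\ge1$,
\[
\big|\langle X_T^n\rangle_c-\sqrt T\,\Gamma^{(n)}(0)\big|+\big|\langle N(x,T)^n\rangle_c-\sqrt T\,\partial_\l^n\mu(x/\sqrt T,0)\big|\le C\,n!\,\e^{-n}\log T .
\]
The Kolmogorov distance between the standardized $X_T$ and the normal law is $O(T^{-1/4})$.
\end{corollary}

\noindent{\it Proof.} The first claim is Cauchy's estimate. It shows that the variance of $X_T$ is of order $\sqrt T$, and that $\log\E e^{i\theta X_T}$ differs from its Taylor polynomial of degree two by $O(\sqrt T|\theta|^3)$ for $|\theta|\le\e/2$. Esseen's smoothing inequality gives the second claim. \qed

\medskip\noindent
{\it Remark.} The stationary process is covered at every density in $(0,1)$. There $\Gamma''(0)=v_0/\rho_0^2$, which is Kollmann's formula. The number $\Gamma^{(4)}(0)$ is the MFT quantity evaluated in \cite{GB}; we have not redone that calculation. For the SEP, the tracer cumulants in \cite{IMS} are read off from the limit $\Gamma$, and Corollary \ref{cor} justifies this exchange of limit and derivatives.

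\medskip\noindent
{\it Remark.} The results are local in $\l$, $\xi$ and $\rho_+-\rho_-$. We make no claim about large steps or about the far tails of the rate function, where \eqref{MFT} may have several solutions.

\medskip\noindent
{\it Remark.} The proof borrows several ideas. Spin coherent states were used in \cite{TKL} to derive the MFT of the SEP formally. Conjugating along a classical trajectory and controlling the number of excitations is the method of \cite{Hepp,RS}. Here it takes the place of the relative entropy estimates of \cite{JM,LS}. Expansions by degree were used for the regularity of diffusion coefficients in \cite{LOV,Ber}. Proposition \ref{prop:dec} combines Varadhan's closed forms \cite{Var} with the compactness method of \cite{AL}. Lemma \ref{lem:forms}(b) is an operator analogue of the second order Boltzmann--Gibbs principle \cite{GJ}. Lemma \ref{lem:dav} uses Davies' method \cite{Dav}, and Appendix \ref{app} uses the parameter trick of \cite{Ang}.

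\section{Decay of the corrector}\label{sec:cor}

\subsection{Spin representation}

We regard $\cF$ as a tensor product of copies of $\mathbb{C}^2$. The operators $a_x^+$ and $a_x^-$ add and remove the point $x$. We put $n_x=a_x^+a_x^-$, and call $\cN=\sum n_x$ the degree. The operator $P_{xy}$ exchanges two sites, and $\Pi_x=\frac12(1-P_{x,x+1})$ is an orthogonal projection. Let
\[
O(\rho)=\begin{pmatrix}\sqrt{1-\rho}&-\sqrt\rho\\ \sqrt\rho&\sqrt{1-\rho}\end{pmatrix},\qquad O^{-1}nO=\rho+\sqrt\chi\,(a^++a^-)+(1-2\rho)n .
\]
Substituting $O^{-1}n_yO$ for each $\eta_y$ in $c_x$ gives a symmetric matrix $c_x(\rho)$, holomorphic in $\rho$. For real $\rho$ it is multiplication by $c_x$ in $L^2(\nu_\rho)$, written in the basis $\prod_{y\in A}(\eta_y-\rho)/\sqrt\chi$. Since $c$ is local, we can fix $\delta_0>0$ such that
\begin{equation}
\Re\big(e^{w\cN}c(\rho)e^{-w\cN}\big)\ge c_-/2\qquad\text{for }|\rho-\rho_0|\le\delta_0,\ |w|\le\delta_0 .
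\label{accr}
\end{equation}

Let $\cK$ be the space $\cF$ with the sites $0,1$ removed. The range of $\Pi_0$ is $\bs\otimes\cK$, where $\bs=|\{1\}\rangle-|\{0\}\rangle$. Let $\cX_n$ be the set of $n$-point subsets of $\Z$ modulo translation, and let $\cX=\bigcup_{n\ge1}\cX_n$. For a function $\Phi$ on $\cX$ put
\[
\nabla\Phi(B)=\Phi(B\cup\{1\})-\Phi(B\cup\{0\}),\qquad B\subset\Z\setminus\{0,1\}.
\]
Thus $B$ is an edge of the graph $\cX$. We write $\dm$ for the diameter of a vertex, and give the edge $B$ the diameter of $B\cup\{0,1\}$. A vertex of $\cX_n$ meets at most $2n$ edges, and at most four of them change its diameter.

The gaps between points identify $\cX_n$ with $\mathbb{N}^{n-1}$. For fixed $n$, each edge of one graph is a path of bounded length in the other. So the Poincar\'e inequality and Rellich's theorem apply on the annuli $\{r\le\dm\le2r\}$.

Let $\cG\subset\cK$ be the closure of the gradients of finitely supported functions. Every element of $\cG$ is a gradient. Conversely,
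\begin{equation}
\nabla\Phi\in\cK\quad\Longrightarrow\quad\nabla\Phi\in\cG .
\label{dens}
\end{equation}
Indeed, in each $\cX_n$ one subtracts from $\Phi$ its mean on a large annulus, cuts off across that annulus, and applies the Poincar\'e inequality.

By \eqref{accr} and the Lax--Milgram lemma, there is a unique $\gamma=\gamma(\rho)\in\cG$ such that
\begin{equation}
\bj:=c(\rho)(\Om+\gamma)\perp\cG ,
\label{cell}
\end{equation}
and it is holomorphic in $\rho$. For real $\rho$, \eqref{cell} is the Euler equation of \eqref{Dvar}. Hence
\begin{equation}
D(\rho)=(\Om+\gamma)\cdot c(\rho)(\Om+\gamma)=\bj(\emptyset).
\label{Dj}
\end{equation}
This extends $D$ holomorphically, with $\Re D\ge c_-/2$.

\subsection{The decay estimate}

\begin{proposition}\label{prop:dec}
We have $\gamma=\nabla\Phi$, where $\Phi$ is holomorphic in $\rho$ and vanishes on $\cX_1$. Uniformly in $|\rho-\rho_0|\le\delta_0$ and $r\ge1$,
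\begin{equation}
\|e^{\delta_0\cN}\gamma1_{\dm>r}\|+\|e^{\delta_0\cN}\bj1_{\dm>r}\|\le Cr^{-11/4},\qquad \|e^{\delta_0\cN}\Phi1_{\dm=r}\|\le Cr^{-9/4}.
\label{dec}
\end{equation}
\end{proposition}

\noindent{\it Proof.} By uniqueness, the solution of \eqref{cell} for the matrix $e^{\delta_0\cN}ce^{-\delta_0\cN}$ is $e^{\delta_0\cN}\gamma$. So we may drop the exponential, and let $c$ range over the compact family in \eqref{accr}.

\smallskip\noindent{\it Step 1: a Hardy inequality in high degree.}
On $\cX_n$ let $F(A)=\sum_{x\in A}x^2-n^{-1}(\sum_{x\in A}x)^2$. The graph Laplacian $\Delta$ is the SEP generator. It maps $\sum x^2$ to $2n$, and $(\sum x)^2$ to the number of allowed moves. Hence $\Delta F\ge2n-2$, while $|\nabla F|\le C\dm$. For finitely supported $\Psi$, summing $|\Psi/\dm|^2\Delta F$ by parts gives
\[
(2n-2)\|\Psi/\dm\|^2\le C\sqrt n\,\|\Psi/\dm\|\,\|\dm\nabla(\Psi/\dm)\|\le C\sqrt n\,\|\Psi/\dm\|\big(\|\nabla\Psi\|+\|\Psi/\dm\|\big).
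\]
Thus, for large $n$,
\begin{equation}
\|\Psi/\dm\|\le Cn^{-1/2}\|\nabla\Psi\| .
\label{hardy}
\end{equation}
By closure, $\gamma$ has on each such $\cX_n$ a potential $\Phi_n$ that satisfies \eqref{hardy}. So does any modification of $\Phi_n$ on a finite set.

\smallskip\noindent{\it Step 2: reduction to finitely many degrees.}
Let $\zeta=\min(1,(\dm+r_0)/R)^4$. The matrix $c$ changes the diameter by a bounded amount. So for a large fixed $r_0$, the operator $\zeta c\zeta^{-1}$ is bounded and has real part at least $c_-/4$. Testing \eqref{cell} with $\nabla(\zeta^2\Phi)$ gives
\[
\|\zeta\gamma\|^2\le CR^{-8}+C\|1_{\dm\le R}\,\zeta\Phi/\dm\|^2 .
\]
By \eqref{hardy} for $\zeta\Phi_n$, the terms on the right with $n>n_0$ are absorbed on the left, for a fixed $n_0$. With $\mathsf E(r)=\|\gamma1_{\dm>r}\|^2$ we obtain
\begin{equation}
\mathsf E(R)\le CR^{-8}+C\sum_{n=2}^{n_0}\|1_{\dm\le R}\,\zeta\Phi_n/\dm\|^2 .
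\label{cacc}
\end{equation}
Here the additive constants in $\Phi_2,\dots,\Phi_{n_0}$ are arbitrary.

\smallskip\noindent{\it Step 3: blow-up.}
Suppose that $r^{11/2}\mathsf E(r)$ is not uniformly bounded. Then there are a convergent sequence of matrices $c$ and radii $R\to\infty$ along which
\[
R^{11/2}\mathsf E(R)=\max_{1\le r\le R}r^{11/2}\mathsf E(r)\to\infty .
\]
Divide $\gamma$ and $\Phi$ by $\mathsf E(R)^{1/2}$, so that $\|\gamma1_{\dm>r}\|^2\le(R/r)^{11/2}$ for $r\le R$. Fix $2\le n\le n_0$, put $m=n-1$, and give $\Phi_n$ mean zero on $\{R\le\dm\le2R\}$.

Let $B_i(A)$ be the edge that moves the $i$-th point of $A$ to the right. Consider
\[
R^{m/2-1}\Phi_n(A)\qquad\text{and}\qquad R^{m/2}(c\gamma)(B_i(A))
\]
as functions of $A/R$, on the cone $\{x_1<\dots<x_n\}$ modulo translation. The second is set to zero when the move is blocked. Along a subsequence, and locally away from the vertex, the first converges in $L^2$ to some $U\in H^1_{\rm loc}$, and the second converges weakly to some $J_i$. We have
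\begin{equation}
\int_{\dm>r}\sum_i|\partial_iU|^2\le Cr^{-11/2}\quad(r\le1),\qquad \int\sum_iJ_i\,\partial_i\varphi=0 .
\label{lim}
\end{equation}
The second relation is the limit of \eqref{cell}. It holds for every smooth $\varphi$ of bounded support that is constant near the vertex. The function $\varphi$ need not vanish on the walls.

We claim that $J_i=D\,\partial_iU$, where $D\ne0$ belongs to the limiting matrix $c$. Take a smooth $\varphi$ with compact support in the open cone. For $B$ within a small multiple of $R$ from the origin, put
\[
\omega_R(B)=R^{-m/2}\sum_{A\in\cX_n}\varphi(A/R)\,\gamma\big(B\cup B_i(A)\big),
\]
and put $\omega_R(B)=0$ otherwise. By the Cauchy--Schwarz inequality, $\omega_R$ is bounded in $\cK$. A weak limit $\omega$ satisfies
\[
\omega(\emptyset)=\int\varphi\,\partial_iU,\qquad (c\omega)(\emptyset)=\int\varphi J_i .
\]

Take a closed path in the graph of finite subsets of $\Z$, not modulo translation. Adding the distant points $B_i(A)$ gives a closed path, along which $\gamma$ sums to zero. Translating each step to the bond $(0,1)$ moves the argument of $\varphi$ by $O(1/R)$. Hence $\omega$ sums to zero along the path, and it is the gradient of a function $F$ of finite sets. The difference $F(B+1)-F(B)$ has zero gradient, so it depends only on $|B|$. It is also a sum of $|B|$ values of $\omega$. If $|B|\ge2$, these tend to zero as $B$ spreads out. So $F$ is translation invariant in degrees at least $2$, and \eqref{dens} gives $\omega-\omega(\emptyset)\Om\in\cG$.

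Next let $\Psi$ be finitely supported on $\cX$. Test \eqref{cell} with the function that equals $R^{-m/2}\varphi(A/R)\Psi(B)$ at the vertex $B\cup B_i(A)$, where $\min B=0$, and vanishes elsewhere. The moves of the distant points and the variation of $\varphi$ contribute $O(1/R)$. In the limit we get $\nabla\Psi\cdot c\omega=0$. By uniqueness in \eqref{cell}, $(c\omega)(\emptyset)=D\,\omega(\emptyset)$. This proves the claim.

\smallskip\noindent{\it Step 4: a Liouville property.}
Reflect $U$ in the walls. By \eqref{lim}, this gives a harmonic function on $\{\sum x_i=0\}\setminus\{0\}$ that is invariant under permutations. It has finite energy at infinity and zero flux around the origin. If $m=1$, it is constant.

If $m\ge2$, expand it in spherical harmonics. The growing modes have infinite energy, and the nonconstant radial mode has nonzero flux. There is no invariant harmonic of degree $1$ or $2$, because the invariant polynomials of degree at most $2$ are spanned by $1$ and $\sum x_i^2$. A decaying mode of degree $j\ge3$ has energy proportional to $r^{2-m-2j}$ outside radius $r$. Since $m+2j-2\ge6>11/2$, it is excluded by \eqref{lim}. Thus $U$ is constant, and $U=0$ by our normalization.

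Now divide \eqref{cacc} by $\mathsf E(R)$. The first term tends to zero. By the Poincar\'e inequality along a chain of annuli, the annulus at scale $r\le R$ contributes at most $C(r/R)^{8-11/2}$. For $r/R$ bounded below, its contribution tends to zero because $U=0$. We get $1\le0$, a contradiction. This proves \eqref{dec} for $\gamma$, and hence for $\bj$.

\smallskip\noindent{\it Step 5: the potential.}
Move the last point of $A\in\cX_n$, $n\ge2$, to $+\infty$. A potential of $\gamma$ converges along this ray. The limit does not depend on $A$, because two rays stay at bounded distance and $\gamma$ tends to zero. Take the limit to be $0$. Summing along the rays, we get
\[
\|\Phi1_{\dm=r}\|\le\sum_{r'>r}\|\gamma1_{\dm=r'}\|\le Cr^{-9/4}.
\]
The same sums show that $\Phi$ is holomorphic in $\rho$. \qed

\subsection{Two identities for the flux}

Testing \eqref{cell} with $\Xi1_{\dm\le r}$ gives, for every function $\Xi$ on $\cX$,
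\begin{equation}
|\bj\cdot1_{\dm\le r}\nabla\Xi|\le Cr^{-11/4}\|\Xi1_{\dm=r}\| .
\label{flux}
\end{equation}
We deduce that
\begin{equation}
\sum_z\bj(\{z\})=\sqrt\chi\,D_\rho .
\label{Drho}
\end{equation}
Write $\rho=\sin^2\theta$. Then $\partial_\theta c=[c,\Sigma]$ with $\Sigma=\sum_z(a_z^+-a_z^-)$. The expression \eqref{Dj} is stationary in $\gamma$, so
\[
2\sqrt\chi\,D_\rho=\partial_\theta D=2\,\bj\cdot\Sigma(\Om+\gamma).
\]
The series converges absolutely by \eqref{dec}. Since $\Sigma$ commutes with exchanges, $\Sigma\gamma=\nabla\Sigma\Phi$. By \eqref{dec}, $\|1_{\dm=r}\Sigma\Phi\|\le Cr$. Hence $\bj\cdot\Sigma\gamma=0$ by \eqref{flux}, and \eqref{Drho} follows.

\section{The generator along the macroscopic trajectory}\label{sec:nf}

\subsection{The conjugation}

We first work on a finite interval $\Lambda$, and replace by $c_-$ the rates whose support leaves $\Lambda$. The matrix
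\[
H=-\mathcal L=2\sum_x\Pi_xc_x\Pi_x
\]
is symmetric. By \eqref{XN} and the graphical construction,
\begin{equation}
\E\,e^{\l N(x,T)}=\lim_{\Lambda\uparrow\Z}p\cdot e^{-TH}q,\qquad p=\bigotimes_y\binom1{e^{\l1_{y\le x}}},\quad q=\bigotimes_y(1-\rin(y))\binom1{e^{\kin(y)}}.
\label{FK}
\end{equation}

In this section and the next, $h(x,t)$ stands for $h(x/L,(1+t)/L^2)$, and likewise for $k$ and $\rho$. We take $0\le t\le T/2$ and put $\ell=\sqrt{1+t}$ and $\jb y=\sqrt{1+y^2}$. By Appendix \ref{app}, also for complex $\xi$, these fields solve \eqref{MFT} and satisfy, for $j=1,2,3$,
\begin{equation}
|\rho-\rho_0|\le C\e,\qquad|\partial_x^jk|\le C\e\,\ell^{-j}\jb{x/\ell}^{-2},\qquad|\partial_x^jh|\le C\e\,\ell^{1-j}L^{-1}\jb{x/L}^{-2}.
\label{hk}
\end{equation}
This section uses only \eqref{MFT} and \eqref{hk}.

Let $g={\rm diag}(1,e^{(k-h)/2})\,O(\rho)$ and $G=\bigotimes_xg(x,t)$. The first column of $g$ is $\sqrt{1-\rho}\,(1,e^k)$, and exchanging $h$ and $k$ turns $g$ into $(g^\tp)^{-1}$. Differentiation gives
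\begin{equation}
g^{-1}dg=\sqrt\chi\,(dk\;a^+-dh\;a^-)+\tfrac12(dk-dh)\big(\rho+(1-2\rho)n\big).
\label{dg}
\end{equation}
We put $u=\sqrt\chi\,k'$, $v=\sqrt\chi\,h'$ and $\beta=\frac12(1-2\rho)(k'-h')$.

Next we turn the corrector into an operator. From now on $r\in\{1,2,4,\dots\}$ and $I_r=[-2r,2r]$. The symbol $\kb fI$ denotes the operator on the sites of $I$ that maps the empty set to $f$ and all other sets to zero. Let $\Phi_r(A)=\Phi(A)/r$ if $r/2<\dm(A)\le r$ and $-r<\min A\le0$, and let $\Phi_r(A)=0$ otherwise. The translates of all the $\Phi_r$ add up to $\Phi$, and $\|e^{\delta_0\cN}\Phi_r\|\le Cr^{-9/4}$. Let $0\le\vartheta\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Put
\[
\sC_y(\rho)=\sum_r\vartheta(r/\ell)\,\kb{\tau^y\Phi_r(\rho)}{y+I_r},\qquad K=\sum_y\big(u_y\sC_y(\rho_y)-v_y\sC_y(\rho_y)^\tp\big),
\]
omitting the terms that do not fit in $\Lambda$. The conjugated generator is
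\[
\cA=e^{-K}G^{-1}HGe^K+e^{-K}G^{-1}\partial_t(Ge^K).
\]

We measure it with a diagonal weight $W$, and write $F^W=WFW^{-1}$. Let $0<\delta\le\min(\delta_0/6,1/100)$. The weight is either $W=e^{w\cN}$ with $0\le w\le\delta$, or the one given by $W(\emptyset)=1$ and
\begin{equation}
W(A)=\Big(\max_{x\in A}m_x\Big)\prod_{x\in A}e^{w_x},\qquad m_x=\jb{x/\ell}^\delta,\quad w_x=\delta\Big(3-\jb{x/\ell}^{-1}-\sqrt{\ell/L}\Big).
\label{W}
\end{equation}
Let $V_x=\ell^{-2}\big(\jb{x/\ell}^{-1}+\sqrt{\ell/L}\big)$, and define
\[
\cD(f)=\sum_x\|\Pi_xf\|^2,\qquad\cQ(f)=\cD(f)+\sum_xV_x\|n_xf\|^2+\ell^{-2}\|f\|^2,\qquad \tn\cE=\sup_f\frac{|(f,\cE^Wf)|}{\cQ(f)} .
\]
We call $\cE$ {\it negligible} if $\tn\cE\le C\e$.

\begin{proposition}\label{prop:nf}
If $\Lambda$ is large enough, depending on $T$, then $\cA=E+\cA_0+\cE$, where $\cE$ is negligible and
\[
E=\sum_x\Big[\chi Dh'k'+\frac\rho2(\dot k-\dot h)\Big](x,t),\qquad\cA_0=2\sum_x\Pi_xc_x(\rho_0)\Pi_x .
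\]
\end{proposition}

\subsection{Form bounds}

Let $\alpha_x=\ell^{-1}\jb{x/\ell}^{-2}+L^{-1}\jb{x/L}^{-2}$ and $\bar\alpha_x=\alpha_x\jb{x/\ell}^{1/8}$, so that $\alpha_xm_x^{10}\le\bar\alpha_x$. The sequences $\alpha,\bar\alpha,m,V$ change by bounded factors over distances $O(\ell)$. Direct summation gives
\begin{equation}
\sum\alpha_x\le C,\qquad\bar\alpha_x\le C\ell V_x\le C/\ell,\qquad\sum\bar\alpha_x^2/V_x\le C\ell,\qquad\sum\bar\alpha_x^2\le C/\ell .
\label{sums}
\end{equation}
Let $\|F\|_*$ be the supremum of $\|e^{\sum w_xn_x}Fe^{-\sum w_xn_x}\|$ over all real sequences with $|w_x|\le\delta_0$ and $|w_{x+1}-w_x|\le1/\ell$. This norm is submultiplicative and invariant under transposition, and $\|\kb fI\|_*=\|e^{\delta_0\cN}f\|$.

Let $F$ be supported in an interval $I$ whose sites are within distance $C\ell$ of $x$. Let $Q$ be the projection on the sets that meet $I$. Fixing the configuration outside $I$, we see that
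\begin{equation}
\|F^{W^{\pm1}}\|\le Cm_x\|F\|_*,\qquad\|(QFQ)^{W^{\pm1}}\|\le C\|F\|_* .
\label{loc}
\end{equation}
An exchange at the bond $x$ changes $\sum_{y\in A}w_y$ by at most $C\delta V_x^{1/2}$. At most four exchanges change $\log\max_Am$, each by at most $\delta/\ell$. Therefore
\begin{equation}
\sum_x\|(\Pi_x^{W^{\pm1}}-\Pi_x)f\|^2\le C\delta^2\cQ(f).
\label{PiW}
\end{equation}
Finally, since $n_{y+1}=P_{y,y+1}n_yP_{y,y+1}$,
\begin{equation}
\big|\,\|n_{y+1}f\|-\|n_yf\|\,\big|\le2\|\Pi_yf\| .
\label{move}
\end{equation}
For a local operator $F$ we write $\mathsf e(F)=(F\Om)(\emptyset)$ and $\mathsf f(F)=\sum_z(F\Om)(\{z\})$.

\begin{lemma}\label{lem:forms}
Let $r,|j|\le C\ell$, and let $F_x$ be supported in $x+I_r$. The following bounds hold, and they also hold for the transposed operators.

\noindent(a) If $\|F_x\|_*\le\alpha_x$, then $\tn{\sum\Pi_{x+j}F_x}\le C\sqrt\ell$. If moreover $F_x\Om=0$, the bound is $C\sqrt r$.

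\noindent(b) If $\|F_x\|_*\le\alpha_x/\ell$, then $\tn{\sum\big(F_x-\mathsf e(F_x)-\mathsf f(F_x)a_x^+-\mathsf f(F_x^\tp)a_x^-\big)}\le Cr$.

\noindent(c) If $|\theta_x|\le\alpha_x\ell^{-3/2}$, then $\tn{\sum\theta_xa_x^+}\le C$.
\end{lemma}

\noindent{\it Proof.} All the arguments apply to $W^{-1}$ as well as to $W$, which gives the transposed statements.

(a) By \eqref{PiW}, the form is at most $C\cQ(f)^{1/2}(\sum\|F_x^Wf\|^2)^{1/2}$. The last sum is at most $C\|f\|^2/\ell$. This uses only $\|F_x^W\|\le C\bar\alpha_x$, and not locality. If $F_x\Om=0$, then $F_x=F_xQ$, and the sum is at most $Cr\sum V_y\|n_yf\|^2$.

(c) The form is at most $C\ell^{-3/2}\sum\bar\alpha_x\|n_xf\|\,\|f\|$. Apply the Cauchy--Schwarz inequality and \eqref{sums}.

(b) Let $I=x+I_r$, and let $\varphi_p$ be the part of $F_x\Om$ of degree $p$. Then $F_x-\mathsf e(F_x)$ is the sum of an operator $Q\tilde FQ$, of the operators $\kb{\varphi_p}I$ with $p\ge1$, and of transposes of operators of the latter kind. By \eqref{loc}, the first contributes at most $C\sum_x(\alpha_x/\ell)\|Qf\|^2\le Cr\cQ(f)$.

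For $p=1$, put $a^+(\varphi_1)=\sum_z\varphi_1(\{z\})a_z^+$. Then $\kb{\varphi_1}I=a^+(\varphi_1)-Qa^+(\varphi_1)Q$. We have
\[
\|a^+(\varphi_1)^WQf\|^2\le Cm_x^2\|\varphi_1\|^2\sum_{y\in I}\|n_yf\|^2,
\]
so the second term again contributes $Cr\cQ(f)$. The difference $a^+(\varphi_1)-\mathsf f(F_x)a_x^+$ is a combination of $O(r)$ operators $Z=a_{z+1}^+-a_z^+$, with coefficients $O(\sqrt r\,\alpha_x/\ell)$. Since $Z=\Pi_zZ+Z\Pi_z$, part (a) bounds their contribution by $Cr^{3/2}\ell^{-1/2}\le Cr$.

For $p\ge2$, we have $\|(\kb{\varphi_p}I)^W\|\le Ce^{-\delta_0p/2}\bar\alpha_x/\ell$, because $w_y\le\delta_0/2$. Group the sites $x$ into blocks $J$ of length $\lceil\ell\rceil$, and let $J^*$ be the $C\ell$-neighborhood of $J$. Let $f_\nu$ be the part of $f$ with $\nu$ points in $J^*$, and put
\[
q_\nu=\nu\|f_\nu\|^2+\ell^2\sum_{z,z+1\in J^*}\|\Pi_zf_\nu\|^2,\qquad q_J=\sum_\nu q_\nu .
\]
Apply \eqref{move} to $n_yf_\nu$, and average over the $\lceil\ell\rceil$ sites that follow $y+i$. For $1\le i\le4r$ this gives
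\[
\|n_yn_{y+i}f_\nu\|^2\le\frac C\ell\sum_{z\in J^*}\|n_yn_zf_\nu\|^2+C\ell\sum_{z,z+1\in J^*}\|n_y\Pi_zf_\nu\|^2 .
\]
The sum over $y\in J+I_r$ is at most $C\nu q_\nu/\ell$. Let $Q_x^{(2)}$ be the projection on the sets with at least two points in $x+I_r$. It follows that
\[
\sum_{x\in J}\|Q_x^{(2)}f_\nu\|\le Cr\sqrt{\nu q_\nu}.
\]
The operator $\kb{\varphi_p}I$ raises $\nu$ by $p$, and its range lies in that of $Q_x^{(2)}$. Also $\nu\le p(\nu-p+1)$. So the block $J$ contributes at most
\[
Cr\frac{\bar\alpha_J}\ell\sum_{p\ge2}e^{-\delta_0p/2}\sum_{\nu\ge p}\sqrt{\nu q_\nu}\,\|f_{\nu-p}\|\le Cr\frac{\bar\alpha_J}\ell\big(q_J+\sqrt{q_J}\,\|f\|\big).
\]
Here a subscript $J$ on $\bar\alpha$ or $V$ means the value at any site of $J$. By \eqref{sums}, $\sum_JV_Jq_J\le C\cQ(f)$ and $\sum_J\bar\alpha_J^2/V_J\le C$. The sum over $J$ is therefore at most $Cr\cQ(f)$. \qed

\subsection{Proof of Proposition \ref{prop:nf}}

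Apart from $\Pi_xc_x(\rho_x)\Pi_x$, every term below that is attached to a site $x$ has weighted norm $O(\e\bar\alpha_x)$. For fixed $T$, the total of these terms within distance $CL$ of $\partial\Lambda$ tends to zero as $\Lambda\uparrow\Z$. We put them in $\cE$ without further mention.

We say that an operator has {\it size} $A$ at $x$ if it is a sum, over $r\le C\ell$, of operators supported in $x+I_r$ with $*$-norm at most $CAr^{-5/4}$. Sizes multiply. Since $5/4>1$, the bounds of Lemma \ref{lem:forms} can be summed over $r$.

\smallskip\noindent{\it Step 1: expansion.}
Removing points does not increase $\max_Am$. Hence $\|(\sC_y^\tp)^W\|\le C$, while $\|\sC_y^W\|\le Cm_y$. The same holds for derivatives in $\rho$. By \eqref{MFT} and \eqref{hk},
\[
\|K^W\|\le C\e,\qquad\|\dot K^W\|\le C\e\,\ell^{-2}.
\]
So $e^{-K}\partial_te^K$ is negligible.

Let $F$ be bounded and supported within a bounded distance of $x$. It meets $O(r)$ terms of $K$ at scale $r$, so $[F,K]$ has size $\e\alpha_x$. A second commutator multiplies the piece at scale $r$ by $O(\e\alpha_xr)$. Since $\sum_rr^{-1/4}<\infty$, Taylor's formula gives
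\[
\|(e^{-K}Fe^K-F-[F,K])^W\|\le C\e^2\alpha_x^2m_x .
\]
In $[F,K]$ we freeze $(u_y,v_y,\rho_y)$ at $y=x$. This costs $C\e\alpha_x\sum_r r^{-5/4}(r/\ell)\le C\e\alpha_x/\ell$ in $*$-norm. The projection $\Pi_x$ commutes with $g(x,t)\otimes g(x,t)$. With \eqref{dg} we obtain, in weighted norm,
\begin{align*}
e^{-K}G^{-1}\Pi_xGe^K&=\Pi_x+\sR_x+O(\e\alpha_xm_x/\ell),\\
e^{-K}G^{-1}c_xGe^K&=c_x(\rho_x)+O(\e\alpha_xm_x).
\end{align*}
Here $\sR_x=[\Pi_x,\mathsf B_x]$ has size $\e\alpha_x$, and
\[
\mathsf B_x=u_x\Big(a_{x+1}^++\sum_y\sC_y(\rho_x)\Big)-v_x\Big(a_{x+1}^-+\sum_y\sC_y(\rho_x)^\tp\Big)+\beta_xn_{x+1}.
\]
Transposing $\sR_x$ amounts to exchanging $h$ and $k$.

Insert these expansions in $H=2\sum\Pi_xc_x\Pi_x$. The errors are of three kinds.
\begin{itemize}
\item Terms $\Pi_xO(\e)\Pi_x$, including the replacement of $c_x(\rho_x)$ by $c_x(\rho_0)$ between two projections. They are negligible by \eqref{loc} and \eqref{PiW}.
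\item Terms $\Pi_xO(\e\bar\alpha_x/\ell)$ and $O(\e\bar\alpha_x/\ell)\Pi_x$. They are negligible by the proof of Lemma \ref{lem:forms}(a).
\item Terms $O(\e\bar\alpha_x^2/\ell)$, including the effect of $e^K$ on $g^{-1}\dot g$. Their sum has weighted norm $O(\e\ell^{-2})$.
\end{itemize}
Write $\equiv$ for equality up to negligible terms, and $c_x$ for $c_x(\rho_x)$. We have shown that
\begin{equation}
\cA\equiv\cA_0+\sum_x\big[2\Pi_xc_x\sR_x+2\sR_xc_x\Pi_x+2\sR_xc_x\sR_x+(g^{-1}\dot g)_x\big].
\label{exp}
\end{equation}

In describing one term we translate $x$ to $0$ and drop the subscript. Let $\Phi^\ell$ be $\Phi$ with its part at scale $r$ multiplied by $\vartheta(r/\ell)$, and let $\bj^\ell=c(\Om+\nabla\Phi^\ell)$. Then
\begin{equation}
\sR\Om=\tfrac12u\,\bs\otimes(\Om+\nabla\Phi^\ell),\qquad\|e^{\delta_0\cN}(\nabla\Phi^\ell-\gamma)\|\le C\ell^{-9/4}.
\label{ROm}
\end{equation}

\smallskip\noindent{\it Step 2: the first order term is a discrete derivative.}
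Let $\by=\bs\otimes\bj$. By \eqref{cell}, it sums to zero over the translates of any set. Put $\by_{\le r}=\by1_{\dm\le r}$, $\by_1=\by_{\le1}$, and $\by_r=\by_{\le r}-\by_{\le r/2}$ for $r\ge2$. Let $r_*$ be the largest scale not exceeding $\ell$, and let $\sJ=\sum_{r\le r_*}\kb{\by_r}{I_r}$. We write
\begin{equation}
2\Pi c\sR=\Pi F-u(1-\Pi)\sJ+u\sJ,\qquad F=2\Pi c\sR-u\sJ .
\label{three}
\end{equation}

The operator $F=\sum F_r$ has size $\e\alpha_x$, and $F\Om=O(\e\alpha_x\ell^{-9/4})$ by \eqref{ROm}. Hence the partial sums $f_r=\sum_{r'\le r}F_{r'}\Om$ satisfy $\|e^{\delta_0\cN}f_r\|\le C\e\alpha_xr^{-5/4}$. Replace $F_r$ by
\[
F_r-\kb{f_r}{I_r}+\kb{f_{r/2}}{I_{r/2}}\qquad(f_{1/2}=0).
\]
The new pieces annihilate $\Om$, and their sum differs from $F$ by $O(\e\alpha_x\ell^{-9/4})$. By Lemma \ref{lem:forms}(a), the first term of \eqref{three} is negligible after summation over $x$.

For the second term, let $\zeta_r=(1-\Pi)\by_{\le r}$. Since $(1-\Pi)\by=0$, we have $\|e^{\delta_0\cN}\zeta_r\|\le Cr^{-11/4}$. Summation by parts gives
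\[
(1-\Pi)\sJ=\sum_{r<r_*}\big(\kb{\zeta_r}{I_r}-\kb{\zeta_r}{I_{2r}}\big)+\kb{\zeta_{r_*}}{I_{r_*}} .
\]
The coefficients of $\zeta_r$ sum to zero in each degree. The spectral gap of the SEP on $I_r$ is at least $C^{-1}r^{-2}$ for any number of particles \cite{CLR}. Summing over the bonds of $I_r$, we can therefore write $\zeta_r=\sum_j\zeta_{r,j}$, where
\[
\zeta_{r,j}=\Pi_j\Big(\sum_i\Pi_i\Big)^{-1}\zeta_r,\qquad\sum_j\|e^{\delta_0\cN}\zeta_{r,j}\|^2\le Cr^2r^{-11/2}.
\]
Each $\zeta_{r,j}$ lies in the range of $\Pi_j$, and the brackets above annihilate $\Om$. Lemma \ref{lem:forms}(a), applied to each of the $O(r)$ bonds, bounds the contribution of scale $r$ by $C\e\,r\cdot r^{-7/4}\cdot r^{1/2}$. This includes $r=r_*$, and it is summable.

For the third term, let $Y_r=-\sum_{j\ge0}\tau^j\by_r$. Then $\by_r=\tau Y_r-Y_r$. The vector $Y_r$ is carried by subsets of $[-r,r]$, and $\|e^{\delta_0\cN}Y_r\|\le Cr^{-7/4}$. With $i=-2r$ and $i'=2r+1$,
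\[
\kb{\by_r}{I_r}=\kb{\tau Y_r}{I_r+1}-\kb{Y_r}{I_r}+Z,\qquad Z=\kb{\tau Y_r}{[i+1,i'-1]}\,(n_{i'}-n_i).
\]
We have $Z\Om=Z^\tp\Om=0$ and $2Z=(1-P_{ii'})Z+Z(1-P_{ii'})$. Write $P_{ii'}$ as a product of $O(r)$ adjacent exchanges. Then $1-P_{ii'}$ is a sum of $O(r)$ terms $\Pi_jU_j$ with $\|U_j\|_*\le C$, and also a sum of such terms $U_j\Pi_j$. By Lemma \ref{lem:forms}(a), $Z$ contributes at most $C\e\,r\cdot r^{-7/4}\cdot r^{1/2}$, which is again summable.

Put $\sY_x(\rho)=\sum_{r\le r_*}\kb{\tau^xY_r(\rho)}{x+I_r}$. We have shown that
\begin{equation}
\sum_x2\Pi_xc_x\sR_x\equiv\sum_x\big[u_{x-1}\sY_x(\rho_{x-1})-u_x\sY_x(\rho_x)\big].
\label{first}
\end{equation}
The bracket has size $\e\alpha_x/\ell$. The part of $\by$ of degree one is $D\bs$. So $\mathsf f(\sY_x)=D$ and $\mathsf e(\sY_x)=\mathsf f(\sY_x^\tp)=0$. The term $2\sR_xc_x\Pi_x$ is treated by transposition, with $h$ and $k$ exchanged.

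\smallskip\noindent{\it Step 3: the second order term.}
The operator $2\sR c\sR$ has size $\e\alpha_x/\ell$. By \eqref{ROm} and \eqref{Dj},
\[
\mathsf e(2\sR c\sR)=uv\,(D+O(1/\ell)).
\]
Let $\mathbf1$ be the indicator of the one-point sets, so that $\Pi\mathbf1=0$. Then
\[
\mathsf f(2\sR c\sR)=-u\,\mathbf1\cdot\mathsf B(\bs\otimes\bj^\ell)=u\Big[-\beta\,\bj^\ell(\emptyset)+v\sum_z\bj^\ell(\{z\})+v\,\bj^\ell\cdot\nabla\Xi\Big],
\]
where $\Xi(A)=\sum_y\mathbf1\cdot\sC_y^\tp|A\rangle$. The function $\Xi$ is translation invariant, and
\[
|\Xi(A)|\le|\Phi(A\setminus\{\min A\})|+|\Phi(A\setminus\{\max A\})| .
\]
Hence $\|e^{\delta_0\cN}\Xi1_{\dm=j}\|\le C$ for all $j$. Since $\bj^\ell$ is carried by $\{\dm\le C\ell\}$, \eqref{flux} and \eqref{ROm} give $\bj^\ell\cdot\nabla\Xi=O(\ell^{-7/4})$. With \eqref{Drho},
\begin{equation}
\mathsf f(2\sR c\sR)=-u\beta D+uv\sqrt\chi\,D_\rho+O(\e\alpha_x\ell^{-2}).
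\label{second}
\end{equation}

\smallskip\noindent{\it Step 4: cancellation.}
Apply Lemma \ref{lem:forms}(b) to \eqref{first}, to its transposed analogue, and to the last two terms of \eqref{exp}. By \eqref{dg}, the scalars add up to $E+O(\e\ell^{-2})$. Up to $O(\e\alpha_x\ell^{-2})$, the coefficient of $a_x^+$ is
\[
\sqrt\chi\,\dot k-(uD)'-u\beta D+uv\sqrt\chi\,D_\rho .
\]
Since $\rho'=\chi(h'+k')$,
\[
(uD)'=\sqrt\chi\,\Big[Dk''+k'(h'+k')\big(\chi D_\rho+\tfrac12(1-2\rho)D\big)\Big].
\]
The terms in $h'k'$ cancel. The coefficient equals $\sqrt\chi\,(\dot k-Dk''-\frac12\sigma_\rho k'^2)$, which vanishes by \eqref{MFT}. In the same way the coefficient of $a_x^-$ is $\sqrt\chi\,(-\dot h-Dh''-\frac12\sigma_\rho h'^2)=0$. The errors are negligible by Lemma \ref{lem:forms}(c). \qed

\section{Factorization of the generating function}\label{sec:evol}

\subsection{Proof of Proposition \ref{prop:fact}}

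We use the weight \eqref{W}. The diagonal operator $\mathcal U=-\partial_t\log W$ is nonnegative because, with $y=x/\ell$,
\[
-\partial_t\log m_x=\frac{\delta y^2}{2\ell^2\jb y^2},\qquad-\dot w_x=\frac\delta{\ell^2}\Big(\frac{y^2}{2\jb y^3}+\frac14\sqrt{\ell/L}\Big).
\]
These formulas show that, for $A\ne\emptyset$,
\[
\ell^{-2}+\sum_{x\in A}V_x\le C\delta^{-1}\mathcal U(A)+C\ell^{-2}\,|A\cap[-\ell,\ell]| .
\]
By \eqref{move}, the form of the last term is bounded by $C\cD$ plus the same form for the interval $(\ell,4\ell]$. The latter is bounded by $C\delta^{-1}\mathcal U$. Hence, for $f\perp\Om$,
\[
\cQ(f)\le C\cD(f)+C\delta^{-1}(f,\mathcal Uf).
\]
Conjugation by $W$ changes $c_x(\rho_0)\Pi_x$ by $O(\delta)$. With \eqref{PiW} this gives $\Re(f,\cA_0^Wf)\ge c_-\cD(f)-C\delta^2\cQ(f)$ for small $\delta$. The constants so far do not depend on $\delta$. We now fix $\delta$ so small that
\begin{equation}
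\Re\big(f,(\cA_0^W+\mathcal U)f\big)\ge c_1\cQ(f)\qquad(f\perp\Om)
\label{coer}
\end{equation}
for some $c_1>0$. The operator in \eqref{coer} and its adjoint annihilate $\Om$.

Consider the vector
\[
\psi(t)=e^{\int_0^tE}\;e^{-K}G^{-1}e^{-tH}\bigotimes_y\sqrt{1-\rho(y,0)}\,\binom1{e^{\kin(y)}} .
\]
By Proposition \ref{prop:nf}, $\partial_t(W\psi)=-(\cA_0^W+\mathcal U+\cE^W)W\psi$. By \eqref{near}, $|k(y,0)-\kin(y)|\le C\e\jb y^{-2}$, so $W\psi(0)=\Om+O(\e)$.

Write $W\psi=b\,(\Om+f)$ with $f\perp\Om$. By polarization, $\cE^W$ is bounded by $C\e$ as a sesquilinear form in the norm $\cQ^{1/2}$. Also $\cQ(\Om)=\ell^{-2}$. So, for small $\e$ and as long as $\|f\|\le1$,
\begin{equation}
|\dot b/b|\le C\e\big(\ell^{-2}+\cQ(f)\big),\qquad\frac d{dt}\|f\|^2\le-c_1\cQ(f)+C\e\,\ell^{-2}.
\label{cone}
\end{equation}
Since $\cQ(f)\ge\ell^{-2}\|f\|^2$, the bound $\|f\|^2\le C\e$ persists up to time $T/2$, and $b$ never vanishes. Integrating \eqref{cone}, we get
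\begin{equation}
|\log b(T/2)|\le C\log T,\qquad|b(T/4)|\le C|b(T/2)| .
\label{b}
\end{equation}
Put $\Theta=e^K\psi/b$ at time $T/2$. Since $W\ge1$, we have $\|\Theta-\Om\|\le C\sqrt\e$.

We treat $p$ in the same way. In macroscopic variables, the fields
\[
(\check h,\check k)(y,t)=(k,h)(y+\xi,1-t)
\]
solve \eqref{MFT} with $\check k(y,0)=\l1_{y\le0}$. They give $\check E$, $\check b$ and $\check\Theta$. For $\xi=x/L$, the translate by $x$ of $\check G(T/2)$ is $(G(T/2)^\tp)^{-1}$. As $H$ is symmetric, we obtain
\[
p\cdot e^{-TH}q=e^{M}\,b\,\check b\;\Theta\cdot\tau^x\check\Theta,
\]
where
\[
M=\frac{L\xi}2\log\frac{1-\rho_+}{1-\rho_-}+\frac12\sum_y\log\frac{(1-\rin(y))^2}{(1-\rho(y,0))(1-\check\rho(y,0))}-\int_0^{T/2}(E+\check E)\,dt .
\]
The quantities $M$, $\log b$, $\log\check b$, $\Theta$ and $\check\Theta$ are holomorphic in $(\xi,\l)$.

Now let $\Lambda\uparrow\Z$ with $T$ fixed. The operator $\cA-2\sum\Pi_xc_x(\rho_x)\Pi_x$ is a sum of terms of norm $O(\alpha_x)$, and it converges strongly to a bounded operator. The remaining part of $\cA$ is bounded relative to $\cN$. The weight $We^{-\delta\cN/2}$ tends to infinity outside finite families of sets. By the theorems of Arzel\`a--Ascoli and Montel, $\psi$ converges along a subsequence, locally uniformly in $(t,\xi,\l)$. The limit solves $\dot\psi=-(\cA_0+\cE)\psi$ on $\cF$ and obeys the same bounds. Proposition \ref{prop:nf} also passes to the limit.

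It remains to replace the sums in $M$ by integrals. By \eqref{hk}, the summand of $E$ has total variation $O(\ell^{-2})$ in $x$, which costs $O(\log T)$. The sum over $y$, and the omitted macroscopic time intervals of length $L^{-2}$, cost $O(1)$. Thus $M=L\tilde\mu+O(\log T)$ for a holomorphic function $\tilde\mu$ independent of $T$. For real $\xi$, in macroscopic variables,
\[
\tilde\mu=\frac12\int\log\frac{(1-\rin(y))^2}{(1-\rho(y,0))(1-\rho(y,1))}\,dy-\int_0^1\!\!\int\Big[\chi Dh'k'+\frac\rho2(\dot k-\dot h)\Big]dy\,dt .
\]
Since $\partial_t\log(1-\rho)=-\rho(\dot h+\dot k)$, this is \eqref{mu}. Hence $\tilde\mu=\mu$ on the whole bidisc. We take $S=M-L\mu+\log b+\log\check b$. \qed

\subsection{Proof of Proposition \ref{prop:mom}}

\begin{lemma}\label{lem:shift}
Let $B(z)$ be a holomorphic family of contractions of $\cF$ on $|\Im z|\le\kappa_0L$, with $B(z+1)=\tau B(z)\tau^{-1}$. Then, for $0\le\kappa\le\kappa_0/2$,
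\[
\|e^{\kappa L|\mom|}B(0)e^{-\kappa L|\mom|}\|\le C(\kappa_0).
\]
\end{lemma}

\noindent{\it Proof.} Cut $[-\pi,\pi]$ into intervals of length of order $1/L$, with centers $p_j$. Let $\mathsf P_j$ be the corresponding spectral projections of $\mom$. The function $\mathsf P_je^{-iz\mom}B(z)e^{iz\mom}\mathsf P_{j'}$ has period $1$, and its norm is at most $Ce^{(p_j-p_{j'})\Im z}$. Shifting the contour, we see that its $n$-th Fourier coefficient has norm at most $Ce^{-\kappa_0L|p_j-p_{j'}+2\pi n|}$. Hence $\|\mathsf P_jB(0)\mathsf P_{j'}\|\le Ce^{-\kappa_0L\,{\rm dist}(p_j,p_{j'})}$, with the distance taken on the circle. The function $|p|$ is $1$-Lipschitz on the circle, and Schur's test gives the result. \qed

\medskip
We prove the proposition for $\Theta$; the proof for $\check\Theta$ is identical. Let $T/4\le t\le T/2$. Then $\cQ\le C\cQ_0$, where $\cQ_0=\sum\Pi_x+(\cN+1)/T$ commutes with $\tau$.

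By Appendix \ref{app}, there is a fixed $\kappa_0>0$ such that the fields $(h,k)(x-z,t)$ extend holomorphically to $|\Re z|\le2$, $|\Im z|\le\kappa_0L$. They still satisfy \eqref{MFT} and \eqref{hk}. They define operators $\cE(z)$ and $K(z)$, which extend to the whole strip by translation. We apply Proposition \ref{prop:nf} with $W=e^{w\cN}$, and then Lemma \ref{lem:shift} to $\cQ_0^{-1/2}\cE(z)^W\cQ_0^{-1/2}$. It follows that $\cE^W$ is still bounded by $C\e\cQ_0$ as a form after conjugation by $e^{\kappa L|\mom|}$. In the same way, $e^K$ stays bounded after this conjugation.

A set of $n$ points can be translated in $n$ moves, starting with its last point. So $\|(\tau-1)f\|^2\le Cn\cD(f)$ in degree $n$, and
\[
(f,|\mom|f)\le C\,(f,\cN f)^{1/2}\,\cD(f)^{1/2}.
\]
On $[T/4,T/2]$, let $\kappa(t)$ increase linearly from $0$ to $\kappa$, and let $w(t)$ decrease linearly from $\delta/2$ to $0$. Put $f=e^{\kappa(t)L|\mom|}e^{w(t)\cN}\psi(t)$. The operator $\cA_0$ commutes with $\mom$. By \eqref{accr},
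\[
\frac12\frac d{dt}\|f\|^2\le-c_-\cD(f)-\frac{2\delta}T(f,\cN f)+\frac{4\kappa L}T(f,|\mom|f)+C\e\,(f,\cQ_0f)\le\frac CT\|f\|^2,
\]
provided that $\kappa$ and $\e$ are small. Since $W\ge e^{\delta\cN}$ for the weight \eqref{W}, we have $\|f(T/4)\|\le2|b(T/4)|$. With \eqref{b} this gives $\|e^{\kappa L|\mom|}\Theta\|\le C$. \qed

\section{From the height to the tracer}\label{sec:X}

In this section $L=\sqrt T$, $Z(x,\l)=\E e^{\l N(x,T)}$, and $\Delta=\max|\rho_\pm-\rho_0|$ is small. We need two crude bounds outside the range of Theorem \ref{thm:N}.

\begin{lemma}\label{lem:dav}
For all $x\in\Z$, $|\theta|\le\pi$ and large $T$,
\[
Z(x,\pm1)\le e^{CL}\,\E e^{\pm N(x,0)},\qquad|Z(x,i\theta)|\le\exp\big[-(\theta^4/C-C\Delta)L\big].
\]
\end{lemma}

\noindent{\it Proof.} Let $U=\bigotimes U_y$, with $U_y^{\pm1}$ bounded and $\Re U^{-1}c_yU\ge c_-/2$. Since $U^{-1}\Pi_yU=\Pi_y+O(\|U_{y+1}-U_y\|)$,
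\begin{equation}
\Re(f,U^{-1}HUf)\ge\frac{c_-}2\cD(f)-C\sum_y\|U_{y+1}-U_y\|^2\,\|f\|^2 .
\label{dav}
\end{equation}

For the first bound take $U_y=e^{F_yn_y}$, where $F$ is the average of $\frac12(\kin(y)-\l1_{y\le x})$ over windows of length $L$. By \eqref{FK} and \eqref{dav}, $Z\le e^{CL}\|Up\|\,\|U^{-1}q\|$. The factors of $Up$ and $U^{-1}q$ are positive, and they are parallel at all but $O(L)$ sites. So the product of the norms is at most $e^{CL}p\cdot q$.

For the second bound let $F$ be the average of $\frac12\Re\kin$, and let $U_0=e^{\sum F_yn_y}$. Then $\|U_0p\|\,\|U_0^{-1}q\|\le e^{C\Delta L}$. Let $\zeta\ne0$ be odd, Lipschitz, compactly supported, and nonnegative on the right. Put
\[
\Sigma=\sum_y\zeta\Big(\frac{y-1/2}L\Big)(a_y^++a_y^-),\qquad U(t)=U_0\,e^{\beta(1-t/T)\Sigma},
\]
with $\beta>0$ small. The coefficients in $\Sigma$ sum to zero. So $\Sigma$ is a sum of $O(L)$ terms $\Pi_yZ_y+Z_y\Pi_y$ with $\|Z_y\|\le CL$, and
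\[
|(f,\Sigma f)|\le CL^{3/2}\cD(f)^{1/2}\|f\| .
\]
With \eqref{dav}, the vector $f(t)=U(t)^{-1}e^{-tH}q$ satisfies $\partial_t\log\|f\|\le C(\beta^2+\Delta)/L$.

In the normalized product vector $U_0^{-1}q$, the mean of $a_y^++a_y^-$ is $2\sqrt{\chi(\rho_0)}\cos(\theta1_{y\le0})+O(\Delta)$. Hence
\[
\|f(0)\|\le\exp\big[(-\beta\theta^2/C+C\beta^2+C\Delta)L\big]\,\|U_0^{-1}q\| .
\]
Finally $|Z|\le\|U_0p\|\,\|f(T)\|$, and we take $\beta$ to be a small multiple of $\theta^2$. \qed

\medskip\noindent
{\it Proof of Theorem \ref{thm:X}.} Let $\mu_T=\mu+R_T/L$, which converges to $\mu$ uniformly. We choose radii $r_1,r_2,r_3$ in this order, each small in terms of the previous ones, and assume $\Delta,|s|\le r_3$.

By \eqref{XN}, $X_T=x$ exactly when $\eta_x(T)=1$ and $N(x-1,T)=0$. Therefore
\[
\P[X_T=x]=\frac1{2\pi i}\int_{-i\pi}^{i\pi}\frac{Z(x,\l)-Z(x-1,\l)}{e^\l-1}\,d\l .
\]
By Lemma \ref{lem:dav}, the part $|\l|\ge r_1$ is $O(e^{-c_2L})$, where $c_2>0$ depends only on $r_1$. For $|\l|\le2r_1$ and $\xi=x/L$, the integrand is $A_Te^{L\mu_T}$, where
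\[
A_T(\xi,\l)=\frac{1-e^{L[\mu_T(\xi-1/L,\l)-\mu_T(\xi,\l)]}}{e^\l-1}\longrightarrow\frac{1-e^{-\partial_\xi\mu}}{e^\l-1}.
\]
The function $A_T$ is holomorphic because $\mu_T(\xi,0)=0$. It is close to $\rho_0$ by \eqref{mu2}.

For complex $|\xi|\le4r_2$, the derivative $\partial_\l^2\mu_T$ is close to $v_0$. So $\mu_T(\xi,\cdot)$ has a unique critical point $\l_T(\xi)=O(r_2)$, and we call the critical value $-\phi_T(\xi)$. Move the segment $[-ir_1,ir_1]$ to its translate through $\l_T$. On the connecting pieces $\Re\mu_T\le-v_0r_1^2/4$. Decreasing $c_2$ if necessary, Laplace's method gives
\begin{equation}
\P[X_T=x]=L^{-1/2}B_T(x/L)\,e^{-L\phi_T(x/L)}+O(e^{-c_2L}).
\label{PX}
\end{equation}
Here $B_T$ is defined by the integral over the translated segment. It is holomorphic, and it converges uniformly to a function without zeros. Moreover
\[
\phi_T=\phi+O(L^{-1}\log L),\qquad\phi(\xi)=\frac{\rho_0^2}{2v_0}\,\xi^2+O(|\xi|^3+r_3).
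\]
If $r_2^2$ is small compared with $c_2$, the first term of \eqref{PX} dominates. This proves \eqref{LD}.

Chernoff's bound in \eqref{XN}, with Theorem \ref{thm:N}, gives $\P[|X_T|>r_2L]\le e^{-r_2^2L/C}$. With Lemma \ref{lem:dav} it gives $\P[|X_T|>x]\le e^{CL-x/C}$ for all $x>0$. So the event $|X_T|>r_2L$ contributes $O(e^{-r_2^2L/C})$ to $\E e^{sX_T}$. The same is true of the errors in \eqref{PX}.

It remains to sum
\[
\Psi(z)=L^{-1/2}B_T(z/L)\,e^{sz-L\phi_T(z/L)}
\]
over the integers $|z|\le r_2L$. Integrate $\pi\cot(\pi z)\Psi(z)$ around the rectangle whose vertical sides pass through half-integers next to $\pm r_2L$ and whose horizontal sides are at height $\pm r_2L/2$. This shows that the sum differs from the integral over the real segment by at most
\[
C\oint|\Psi(z)|\,e^{-2\pi|\Im z|}\,|dz| .
\]
On the vertical sides $\Re\phi_T\ge r_2^2/C$. On the horizontal sides the integrand is at most $e^{(Cr_2^2-\pi r_2)L}$. So the difference is $O(e^{-r_2^2L/C})$.

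The phase $s\xi-\phi_T(\xi)$ has a critical point of size $O(r_3)$, with critical value $\Gamma_T(s)=\Gamma(s)+O(L^{-1}\log L)$. We translate the segment through this point and apply Laplace's method again. Since $|\Gamma_T|\le Cr_3$, all the errors above are of smaller order, and
\[
\E e^{sX_T}=\big(B(s)+o(1)\big)\,e^{L\Gamma_T(s)}
\]
uniformly in $s$, where $B$ is holomorphic and has no zeros. This is \eqref{GFX}. \qed

\appendix
\section{Solution of the macroscopic equations}\label{app}

We prove Proposition \ref{prop:MFT}, together with the bounds and continuations used above. All variables are macroscopic.

\smallskip\noindent{\it The norm.}
Let $\omega(y,t)=\sqrt t/(t+y^2)$, $\lambda_0(t)=\sqrt{t(1-t)}$ and $\varpi(t)=t^{-1/2}(1-t)^{-1/4}$. Let $[F](y,t)$ be the $C^{1,1/2}$ norm of $z\mapsto F(y+\lambda_0z,t)$ on $|z|\le1$. Let $\|k\|$ be the least $A$ such that
\[
|k'|\le A\,\omega,\qquad[k'']\le A\,\omega\varpi .
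\]
For $h$ we use the same norm centered at the terminal jump, with $t$ replaced by $1-t$. The values at $y=-\infty$ are fixed by \eqref{BC}.

\smallskip\noindent{\it A linear estimate.}
Let $D_0=D(\rho_0)$ and $U(t)=\int_0^te^{(t-t')D_0\partial_y^2}F(t')\,dt'$. We claim that
\begin{equation}
[F]\le\omega\varpi\quad\Longrightarrow\quad\|U\|\le C,\qquad|U|\le C\jb{y/\sqrt t}^{-2}.
\label{lin}
\end{equation}
The $j$-th derivative of the heat kernel at time $\theta$ is at most $C\theta^{-j/2}\omega(\cdot,\theta)$. Cauchy kernels form a convolution semigroup. So the integrand for $\partial_y^jU$ is at most
\[
C\,\omega(y,t)\,(t-t')^{-j/2}\,\varpi(t').
\]
This gives the bounds on $U$ and $U'$. For $j=2,3,4$, it bounds the contribution of $t'<t-\lambda_0^2/2$ by $C\omega\varpi\lambda_0^{2-j}$, as required.

On the remaining time interval the weights are comparable. We rescale by $\lambda_0$ and split $F$ by a partition of unity. To the nearby pieces we apply the classical Schauder estimate
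\[
\Big\|\partial_y^2\int_0^1e^{\theta\partial_y^2}F_\theta\,d\theta\Big\|_{C^{1,1/2}}\le C\sup_\theta\|F_\theta\|_{C^{1,1/2}} .
\]
The distant pieces are summed using the Gaussian decay of the kernel and the bound $\omega(y_1,t)\le C\jb{(y-y_1)/\lambda_0}^2\omega(y,t)$. This proves \eqref{lin}.

\smallskip\noindent{\it The fixed point.}
Let $z(t)$ be a smooth path with $z(0)=0$ and $z(1)=\xi$. For the fields $(h,k)(y+z(t),t)$ both jumps are at $y=0$, and the first equation becomes
\[
\dot k-D_0k''=F,\qquad F=(D(\rho)-D_0)k''+\tfrac12\sigma_\rho k'^2+\dot z\,k' .
\]
The second equation is analogous. Suppose that $|\l|,|\rho_\pm-\rho_0|\le\e$, and that $\|h\|,\|k\|\le A$ with $A$ small. Since $\int\omega\,dy=\pi$ and $\lambda_0\omega\le1$, we have $[\rho-\rho_0]\le C(\e+A)$. Hence
\[
[F]\le C\big(\e+A+\|\dot z\|_\infty\big)\,A\,\omega\varpi ,
\]
with the corresponding bound for differences. The heat evolutions of the two steps have norm $O(\e)$. By \eqref{lin}, the Duhamel map is a contraction on a ball of fixed small radius, provided that $\e$ and $\|\dot z\|_\infty$ are below a fixed threshold. This holds for complex $\l$, $\rho_\pm$ and $z$, and the fixed point is holomorphic in all of them. It has norm at most $C\e$, which gives \eqref{hk}. Also
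\begin{equation}
|k(y,t)-k(y,0)|\le C\e\jb{y/\sqrt t}^{-2},
\label{near}
\end{equation}
and symmetrically for $h$. These bounds make the integrals in \eqref{mu} absolutely convergent.

\smallskip\noindent{\it Continuation.}
Two real paths with the same endpoints differ by $O(\min(t,1-t))$, and such a translation changes the norm by a bounded factor. By uniqueness, they give the same solution in the original frame.

Take $z=\xi z_1+\zeta z_2$. Here $z_1=0$ on $[0,3/4]$ and $z_1(1)=1$, while $z_2=1$ on $[1/8,3/4]$ and $z_2(0)=z_2(1)=0$. With $\zeta=0$, this continues $(h,k)$ to small complex $\xi$ for $t\le3/4$. For $1/8\le t\le3/4$, it continues $(h,k)(y+\zeta,t)$ to a disc in $\zeta$ whose radius does not depend on $\e$. In these time ranges $\dot z=0$, so the continued fields solve \eqref{MFT}. The fields $(\check h,\check k)$ are continued symmetrically. Writing \eqref{mu} in the moving frame continues $\mu$.

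\smallskip\noindent{\it Expansion of $\mu$.}
For $\l=0$ we have $h=0$, so $\mu=0$. Let $\rho_\pm=\rho_0$ and $d(y)=h(y,0)-\l1_{y\le0}$. The first integrand in \eqref{mu} is $\rho_0d+\chi d^2/2+O(d^3)$. To first order in $\l$, $h$ solves the backward heat equation. An integration by parts gives
\[
\mu=\rho_0\,\xi\l+\chi(\rho_0)\Big[\frac12\int d^2\,dy+D_0\int_0^1\!\!\int h'^2\,dy\,dt\Big]+O(\l^3).
\]
At $\xi=0$ and to leading order, the two terms in the bracket are $(1-1/\sqrt2)\,\l^2\sqrt{D_0/\pi}$ and $\l^2\sqrt{D_0/(2\pi)}$. This proves \eqref{mu2}. \qed

\end{document}
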